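\documentclass[reqno]{amsart}
\usepackage{amssymb}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\eps{\varepsilon}
\def\cC{\mathcal C}
\def\cO{\mathcal O}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Global branches of onduloid-type domains]{Global branches of onduloid-type domains for overdetermined elliptic problems: from the cylinder to a chain of balls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.}
We construct global branches of periodic domains $\Omega\subset\R^{n+1}$, $n\ge1$, in which $\Delta u+f(u)=0$ has a positive bounded solution with zero Dirichlet data and constant Neumann data. Such a branch bifurcates from every cylinder $B\times\R$ whose section carries a positive Dirichlet solution with nonzero normal derivative. No nondegeneracy is required. If $f(0)\ge0$ and no nonnegative entire solution has the same maximum, the branch contains all neck radii smaller than the radius of $B$ and ends at a chain of tangent balls, as the onduloids of Delaunay do. This applies in every dimension to $f(u)=1$, $\lambda u$, $\lambda e^u$, $u-u^3$ and to subcritical powers. The proof combines a degree argument with a priori estimates for the boundary.

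\smallskip
\noindent\textbf{Keywords:} Overdetermined problems; global bifurcation; curvature estimates; Delaunay surfaces.

\section{Introduction and statement of the main results}

We are concerned with unbounded domains $\Omega\subset\R^{n+1}$, $n\geq1$, in which one can solve
\begin{equation}\label{P}
\begin{cases}
\Delta u+f(u)=0&\text{in }\Omega,\\
u>0&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega,\\
\partial_\nu u=-c&\text{on }\partial\Omega.
\end{cases}
\end{equation}
Here $f:[0,+\infty)\to\R$ is locally $C^{1,\alpha}$ with $0<\alpha<1$, $\nu$ is the outer unit normal, and $c>0$ is a constant which is not prescribed.

\medskip

By Serrin's theorem \cite{S71}, the only bounded smooth domains of this kind are balls. Berestycki, Caffarelli and Nirenberg \cite{BCN97} conjectured that, if $u$ is bounded and the complement of $\Omega$ is connected, then $\Omega$ or its complement is a ball, a half-space or a generalized cylinder. Sicbaldi \cite{S10} disproved this for $f(u)=\lambda u$ with periodic perturbations of a cylinder, which form a smooth curve by \cite{SS12}. Fall, Minlend and Weth \cite{FMW17} treated $f\equiv1$. For the Allen--Cahn equation, del Pino, Pacard and Wei \cite{DPW15} found domains whose boundaries are close to large dilations of Delaunay surfaces.

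General nonlinearities were considered by Ruiz, Sicbaldi and Wu \cite{RSW22}. They obtain a local curve of periodic domains bifurcating from $B\times\R$ under two assumptions. The first is that the Dirichlet problem in the ball $B\subset\R^n$ has a positive solution with nonzero normal derivative. The second is that this solution is nondegenerate among radial functions.

\medskip

These domains are modelled on the constant mean curvature onduloids of Delaunay, which join the cylinder to a chain of tangent spheres. Local bifurcation only sees the beginning of such a family. The whole family is known for $f$ constant in the plane. In that case D\'avila, del Pino, Musso and Wheeler \cite{DDMW} found domains near a chain of discs. Cerezo, Fern\'andez and Mira \cite{CFM} then used elliptic functions to join the strip to the chain, and Hauswirth and Mira \cite{HM} proved that there are no other bands. The last two works rely on complex analysis and integrable systems, and are specific to the planar torsion equation. It is suggested in \cite[Section 1.2]{HM} that a global structure may also exist for $f(u)=\lambda u$. An abstract global bifurcation theorem is applied to the torsion problem in \cite{DLL}. Apart from the planar torsion case, we know of no result that identifies the far end of the branch.

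\medskip

The purpose of this paper is to follow the branch globally, in all dimensions and for general $f$. Of the two assumptions of \cite{RSW22} we keep only the first.

\medskip
\textbf{Assumption 1:} In some ball $B_R\subset\R^n$ there is a positive solution $\phi\in C^{2,\alpha}(\overline{B_R})$ of
\[
\Delta\phi+f(\phi)=0\ \text{ in }B_R,\qquad \phi=0,\quad\partial_\nu\phi\neq0\ \text{ on }\partial B_R.
\]

By \cite{GNN}, $\phi$ is radial and $\phi'<0$ on $(0,R]$. We put $a=\phi(0)$ and $c_0=-\phi'(R)$.

Write $(x,t)\in\R^n\times\R$ and $r=|x|$, and fix $\mu=\alpha/2$. An \emph{onduloid of height $a$} is a quadruple $p=(L,c,h,u)$ with the following properties:
\begin{itemize}
\item $L,c>0$, and $h\in C^{2,\mu}(\R)$ is positive, even and $2L$-periodic;
\item $u\in C^{2,\mu}(\overline\Omega)$ solves \eqref{P} in $\Omega=\{|x|<h(t)\}$, is radial in $x$, is even and $2L$-periodic in $t$, and $u(0,0)=a$;
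\item $u_r<0$ in $\overline\Omega\cap\{r>0\}$, and $u_t<0$ in $\overline\Omega\cap\{0<t<L\}$.
\end{itemize}
In particular $\max u=a$, and $h'=-u_t/u_r<0$ on $(0,L)$. So $\Omega$ has exactly one bulge and one neck in each period, and we call $h(L)$ the \emph{neck radius}. Quadruples are given the topology of convergence of $L$ and $c$, together with $C^{2,\mu}$ convergence of
\begin{equation}\label{hat}
\hat h(s)=h(Ls),\qquad \hat u(y,s)=u\big(\hat h(s)y,Ls\big),\qquad (y,s)\in\Sigma:=\overline{B_1}\times\R/2\Z .
\end{equation}

Our main result is the following.

\begin{theorem}\label{T1}
Let $n\ge1$, let $f$ be locally $C^{1,\alpha}$, and let Assumption 1 hold. Then there are $L_*>0$ and a connected set $\cC$ of onduloids of height $a$ which, near the cylinder $p_*=(L_*,c_0,R,\phi)$, is a continuous curve issuing from $p_*$. At least one of the following alternatives holds.
\begin{itemize}
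\item[(A)] \emph{The branch ends at a chain of tangent balls.} Every number in $(0,R)$ is the neck radius of an element of $\cC$, and $\{p\in\cC\cup\{p_*\}:h(L)\ge\eps\}$ is compact for each $\eps>0$. Moreover, \eqref{P} has a radial solution $\Phi$ with $\Phi(0)=a$ in a ball of $\R^{n+1}$, of radius $\rho$, and every sequence in $\cC$ with $h_k(L_k)\to0$ satisfies $L_k\to\rho$, $c_k\to-\Phi'(\rho)$ and
\begin{equation}\label{chain}
h_k(t)\to\sqrt{\rho^2-\dist(t,2\rho\Z)^2},\qquad u_k(x,t)\to\sum_{j\in\Z}\Phi(x,t-2j\rho)
\end{equation}
locally uniformly. Here $u_k$ and $\Phi$ are extended by zero.
\item[(B)] \emph{The domains fill the space.} Along a sequence in $\cC$ we have $\dist(0,\partial\Omega_k)\to\infty$, and $u_k$ converges in $C^2_{loc}$ to a solution of
\begin{equation}\label{entire}
\Delta U+f(U)=0\ \text{ in }\R^{n+1},\qquad 0\le U\le U(0)=a .
\end{equation}
\item[(C)] $f(0)<0$ and $\inf_{\cC}c=0$.
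\end{itemize}
\end{theorem}

A Liouville theorem is therefore enough to produce a complete family.

\begin{theorem}\label{T2}
In the setting of Theorem \ref{T1}, suppose that $f(0)\ge0$ and that \eqref{entire} has no solution. Then \textup{(A)} holds. If in addition $f$ extends analytically to a neighborhood of $[0,a]$, there is a continuous path $[0,1)\to\cC\cup\{p_*\}$ which starts at the cylinder and converges to the chain of balls in the sense of \eqref{chain}.
\end{theorem}

Put $q_S=\frac{n+3}{n-1}$ if $n\ge2$, and $q_S=\infty$ if $n=1$. We check in Section \ref{S7} that both Assumption 1 and conclusion (A) hold in the following cases.
\begin{itemize}
\item[(1)] $f>0$ on $(0,a]$, and either $n=1$ or $\liminf_{s\to0^+}f(s)s^{-\frac{n+1}{n-1}}>0$. This covers $f\equiv1$, $f(u)=\lambda u$ and $f(u)=\lambda e^u$ for all $a,\lambda>0$, and $f(u)=u-u^3$ for all $a\in(0,1)$. These four functions are analytic.
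\item[(2)] $f(u)=u^q$ with $1<q<q_S$, for all $a>0$.
\item[(3)] $f(u)=u^q-u$ with $1<q<q_S$, for all large $a$.
\end{itemize}
The exponent $q_S$ in (2) is sharp, and neither (B) nor (C) can be removed from Theorem \ref{T1}; see Remark \ref{sharp}. We make no uniqueness claim. For the planar torsion problem, the description in \cite{CFM,HM} is more precise than ours.

\medskip

Let us comment on the proof. In \cite{RSW22} the mean radius of the domain is fixed, and the Dirichlet problem is solved first, which requires nondegeneracy. We fix the maximum of $u$ instead, leave the mean radius free, and solve for $u$ and $\Omega$ together. The linearization is then a Robin problem, and the Crandall--Rabinowitz theorem always applies, at the period found in \cite{RSW22}. The branch is continued by a degree argument with preservation of monotonicity, following the scheme of Rabinowitz \cite{R71} that is familiar for water waves \cite{CS04}.

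The main work is to show that the boundary can only degenerate on the axis. Both our curvature estimate and the roundness of the limit come from a quotient of two solutions of the linearized problem, tested with a logarithmic cutoff. This device goes back to the work on De Giorgi's conjecture in the plane \cite{BCN97b,GG98}. Here it is available in every dimension, because we use it in the meridian half-plane. Related curvature estimates for planar problems are proved in \cite{RRS17,KW,HM}.

\medskip

Section \ref{S2} collects preliminary facts. In Section \ref{S3} we formulate the problem and find the local branch, and Section \ref{S4} shows that monotonicity persists. Section \ref{S5} contains the a priori estimates, which are used in Section \ref{S6} to describe limits of onduloids. The theorems are proved in Section \ref{S7}.

\section{Some preliminaries about regularity and the linearized problem}\label{S2}

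Only the values of $f$ on $[0,a]$ matter in the theorems. We therefore assume from now on that $f\in C^{1,\alpha}(\R)$ has compact support. For $\Omega=\{|x|<h(t)\}$ we write
\[
D=\{(r,t):0<r<h(t)\},\qquad \Gamma=\{(r,t):r=h(t)\},
\]
and we denote by $\kappa$ the curvature of $\Gamma$. Functions that are radial in $x$ are also regarded as functions on $D$. The planar disc of center $q$ and radius $s$ is $\mathbb D_s(q)$.

The first lemma is a quantitative form of the regularity theorem of Kinderlehrer and Nirenberg \cite{KN}. Given $g\in C^2$ with $g(0)=g'(0)=0$ and $|g''|\le2$, and $\sigma\le1/4$, consider the box
\[
S_\sigma=\{z\in\R^2:|z_1|<\sigma,\ g(z_1)<z_2<\sigma\}.
\]
It contains the triangle $\{|z_1|<z_2<\sigma\}$.

\begin{lemma}\label{reg}
Let $v\in C^2(\overline{S_{\sigma_0}})$ solve $\Delta v+b\cdot\nabla v+\tilde f(v)=0$, with $v=0$ and $\partial_\nu v=-1$ on the graph of $g$. Suppose that $\|\nabla v\|_\infty+\|b\|_{C^2}+\|\tilde f\|_{C^{1,\alpha}}\le K$. Then
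\[
\|g\|_{C^{3,\alpha}([-\sigma,\sigma])}+\|v\|_{C^{3,\alpha}(\overline{S_\sigma})}\le C,
\]
where $\sigma\in(0,\sigma_0)$ and $C$ depend only on $\sigma_0$, $K$ and $\alpha$.
\end{lemma}

\begin{proof}
Boundary estimates for the Dirichlet problem \cite[Section 8.11]{GT} bound $v$ in $C^{1,\alpha}$ near $0$. Hence $v_{z_2}\ge1/2$ in a box of controlled size. The function $w$ defined by $v(y_1,w(y))=y_2$ is then bounded in $C^{1,\alpha}$ in a half-disc, and
\[
\partial_1\Big(\frac{w_1}{w_2}\Big)-\partial_2\Big(\frac{1+w_1^2}{2w_2^2}\Big)=b(y_1,w)\cdot\frac{(-w_1,1)}{w_2}+\tilde f(y_2),
\qquad \frac{1+w_1^2}{2w_2^2}=\frac12\ \text{ on }\{y_2=0\}.
\]
This is a uniformly elliptic equation with a conormal boundary condition. The difference quotients of $w$ in $y_1$ solve linear conormal problems with $C^{0,\alpha}$ coefficients, whose right-hand sides are $y_1$-derivatives of functions bounded in $C^{0,\alpha}$. Schauder estimates bound $w_1$ in $C^{1,\alpha}$, and the equation then bounds $w$ in $C^{2,\alpha}$. Coefficients and data have now gained one derivative, and repeating the argument bounds $w$ in $C^{3,\alpha}$. Since $g=w(\cdot,0)$, the lemma follows.
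\end{proof}

Let $u$ be radial in $x$ and solve \eqref{P}, except possibly for the sign condition. Let $q\in\Gamma$ have radial coordinate $r(q)$, and let $O$ be the rotation of the plane with $Oe_2=-\nu(q)$. We will apply Lemma \ref{reg} to
\begin{equation}\label{resc}
v(z)=\frac{u(q+\lambda Oz)}{c\lambda},\qquad 0<\lambda\le\min\{1,r(q)/2\}.
\end{equation}
In this case $b=(n-1)\lambda r^{-1}O^{T}e_r$ and $\tilde f(s)=\lambda f(c\lambda s)/c$. For $|z|\le1$ their norms are controlled by $n$, $f$ and positive upper and lower bounds for $c$. In particular, if $h$ and $u$ are $C^{2,\mu}$, then they are $C^{3,\alpha}$ up to the boundary.

\medskip

Let $H$ be the sum of the principal curvatures of $\partial\Omega$, taken positive for a ball, and set
\[
\beta=H-\frac{f(0)}{c}.
\]
Since $|\nabla u|$ is constant on $\partial\Omega$ and $u_{\nu\nu}-cH+f(0)=0$ there, we have
\begin{equation}\label{hess}
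\nabla u=-c\,\nu,\qquad D^2u\,\nu=c\beta\,\nu\qquad\text{on }\partial\Omega .
\end{equation}
If $\mathbf k$ is a Killing field, then $\nu\cdot\partial_\nu\mathbf k=0$, and it follows that $\psi=\mathbf k\cdot\nabla u$ solves
\begin{equation}\label{lin}
\Delta\psi+f'(u)\psi=0\ \text{ in }\Omega,\qquad \partial_\nu\psi+\beta\psi=0\ \text{ on }\partial\Omega .
\end{equation}

The next lemma says that all cylinders are unstable; compare \cite[Lemma 2.2]{RSW22}.

\begin{lemma}\label{unst}
Let $m\ge1$, and let $\varphi$ be a radial solution of $\Delta\varphi+f(\varphi)=0$ in a ball $B\subset\R^m$, with $\varphi=0$ and $\partial_\nu\varphi=-c<0$ on $\partial B$. The first eigenvalue $\gamma_1$ of $-\Delta-f'(\varphi)$ in $B$, with boundary condition $\partial_\nu\psi+\beta\psi=0$, is negative. Moreover, there is $\xi\in C_c^1(\R^m\times\R)$, radial in the first factor, such that
\[
\int_{B\times\R}\big(|\nabla\xi|^2-f'(\varphi)\xi^2\big)+\int_{\partial B\times\R}\beta\xi^2<0 .
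\]
\end{lemma}

\begin{proof}
By \eqref{lin}, $\partial_{x_1}\varphi$ is an eigenfunction with eigenvalue $0$. It changes sign, so $\gamma_1<0$. The first eigenfunction $\psi_1$ is positive and unique up to a factor, hence radial. Take an extension of $\psi_1(x)\eta(t)$, where $\eta\in C_c^1(\R)$ satisfies $\int\eta'^2<-\gamma_1\int\eta^2$.
\end{proof}

From now on $\gamma_1$ and $\psi_1$ refer to the solution $\phi$ of Assumption 1. We normalize $\psi_1(0)=1$ and define
\[
L_*=\pi/\sqrt{-\gamma_1}.
\]

We will use two quadratic forms in the meridian half-plane:
\begin{align*}
Q(\xi)&=\int_D\big(|\nabla\xi|^2-f'(u)\xi^2\big)r^{n-1}+\int_\Gamma\beta\xi^2r^{n-1},\\
Q_1(\xi)&=Q(\xi)+(n-1)\int_D\xi^2r^{n-3}.
\end{align*}
Put $\chi=tu_r-ru_t$. The functions $u_t$, $\frac{x_1}{r}u_r$ and $\frac{x_1}{r}\chi$ come from Killing fields, so they solve \eqref{lin}. Thus $u_r$ and $\chi$ satisfy $\Delta\psi+f'(u)\psi=(n-1)r^{-2}\psi$, with the same Robin condition. Multiplying each equation by $\psi\eta^2$ and integrating by parts, we get
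\begin{align}
Q(u_t\eta)&=\int_Du_t^2|\nabla\eta|^2r^{n-1},\label{id0}\\
Q_1(\psi\eta)&=\int_D\psi^2|\nabla\eta|^2r^{n-1}\qquad\text{for }\psi=u_r\text{ and for }\psi=\chi .\label{id1}
\end{align}
Here $\eta$ is Lipschitz with compact support in $\overline D$, and in \eqref{id1} this support must avoid the axis. Taking $\eta=\xi/u_t$ or $\eta=\xi/u_r$ gives the following.

\begin{lemma}\label{stab}
For an onduloid, $Q(\xi)\ge0$ if $\xi\in C^1_c(\overline D\cap\{0<t<L\})$, and $Q_1(\xi)\ge0$ if $\xi\in C^1_c(\overline D\cap\{r>0\})$.
\end{lemma}

\section{Formulation of the problem and the local branch}\label{S3}

All function spaces in this section consist of functions that are radial in the first variable, and even and periodic in the last one. Let
\begin{align*}
X&=\R\times C^{2,\mu}(\R/2\Z)\times\{\hat u\in C^{2,\mu}(\Sigma):\hat u=0\text{ on }\partial\Sigma\},\\
Y&=C^{0,\mu}(\Sigma)\times C^{1,\mu}(\R/2\Z)\times\R .
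\end{align*}
We write $w=(c,\hat h,\hat u)\in X$, and identify $p=(L,w)$ with $(L,c,h,u)$ through \eqref{hat}. Let $V\subset\R\times X$ be the open set where $L,c,\hat h>0$ and $\partial_r\hat u<0$ on $\partial\Sigma$. With $\Theta(y,s)=(\hat h(s)y,Ls)$, define $G:V\to Y$ by
\[
G(p)=\Big((\Delta u+f(u))\circ\Theta,\ \ c-|\nabla u|\circ\Theta\big|_{\partial\Sigma},\ \ u(0,0)-a\Big),
\]
and put $Z=G^{-1}(0)$.

The map $\hat u\mapsto f'(\hat u)$ is locally bounded into $C^{0,\alpha}$ and continuous into $C^0$, hence continuous into $C^{0,\mu}$. So $\hat u\mapsto f(\hat u)$ is $C^1$. All the other terms of $G$ are analytic. Thus $G$ is $C^1$, and $D_LD_wG$ exists and is continuous. The cylinder corresponds to a point $w_0\in X$ with $G(L,w_0)=0$ for all $L>0$. We measure the amplitude by the linear functional
\[
\ell(p)=\ell(w)=\tfrac12\big(\hat u(0,0)-\hat u(0,1)\big),
\]
which vanishes at $w_0$ and is positive on onduloids.

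\begin{lemma}\label{fred}
At every $p\in Z$ the operator $D_wG(p)$ is Fredholm of index $0$. Hence $DG(p)$ is Fredholm of index $1$.
\end{lemma}

\begin{proof}
To a variation $(\dot h,\dot v)$ of $(\hat h,\hat u)$ we associate
\[
\psi=\dot v\circ\Theta^{-1}-\frac{\dot h(t/L)}{h(t)}\,x\cdot\nabla_xu ,
\]
which is the variation of $u$ at a fixed point of space. On the boundary $\psi=-\dot h\,u_r$. Since $u\in C^{3,\alpha}$ and $u_r\neq0$ on $\partial\Omega$, the map $(\dot h,\dot v)\mapsto\psi$ is an isomorphism onto $C^{2,\mu}(\overline\Omega)$. By \eqref{hess}, $\nabla|\nabla u|=\beta\nabla u$ on $\partial\Omega$. So the variation of $|\nabla u|\circ\Theta$ on the boundary is $-\partial_\nu\psi+\dot h\beta u_r=-\partial_\nu\psi-\beta\psi$. Omitting the composition with $\Theta$, we find
\begin{equation}\label{DG}
D_wG(p)(\dot c,\psi)=\big(\Delta\psi+f'(u)\psi,\ \ \partial_\nu\psi+\beta\psi+\dot c,\ \ \psi(0,0)\big).
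\end{equation}
This is a compact perturbation of the isomorphism $(\dot c,\psi)\mapsto(\Delta\psi-\psi,\partial_\nu\psi,\dot c)$.
\end{proof}

\begin{proposition}\label{local}
Near $p_*=(L_*,w_0)$, the set $Z$ consists of the line $\{(L,w_0)\}$ and a continuous curve $p(\eps)$, $|\eps|<\eps_0$, with $p(0)=p_*$ and $\ell(p(\eps))=\eps$. For $\eps\ne0$, the linear map $(DG(p(\eps)),\ell)$ is injective.
\end{proposition}

\begin{proof}
Let $(\dot c,\psi)$ lie in the kernel of \eqref{DG} at $p_*$, and expand $\psi$ in the functions $\cos(k\pi t/L_*)$. For $k\ge1$, the $k$-th coefficient solves the eigenvalue problem of Lemma \ref{unst} with eigenvalue $k^2\gamma_1$. It therefore vanishes for $k\ge2$, and it is a multiple of $\psi_1$ for $k=1$. The coefficient with $k=0$ is a multiple of the regular radial solution $\psi_0$ of $\Delta\psi_0+f'(\phi)\psi_0=0$ with $\psi_0(0)=1$. This multiple is fixed by $\psi(0,0)=0$, and the boundary condition only determines $\dot c$. So the kernel is spanned by the vector $e$ given by
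\[
\psi=\Psi-\psi_0,\qquad \Psi=\psi_1(x)\cos(\pi s),\qquad \dot c=\psi_0'(R)+\beta\psi_0(R),
\]
where $s=t/L$. Note that $\ell(e)=1$. By Lemma \ref{fred} the range has codimension one.

In the variables $(x,s)$, the operator $D_wG(L,w_0)$ depends on $L$ only through the term $L^{-2}\psi_{ss}$. Hence $D_LD_wG(p_*)e=(2\pi^2L_*^{-3}\Psi,0,0)$. Suppose that this vector were of the form \eqref{DG}. The function $\Psi$ solves \eqref{lin} and has zero mean on the boundary, so Green's formula would give $\int\Psi^2=0$, which is false.

We conclude as in the proof of the Crandall--Rabinowitz theorem \cite[Theorem 1.7]{CR71}. For $\omega\in X_0=X\cap\ker\ell$ put
\[
\widetilde G(\eps,L,\omega)=\int_0^1D_wG\big(L,w_0+\theta\eps(e+\omega)\big)(e+\omega)\,d\theta ,
\]
which equals $\eps^{-1}G(L,w_0+\eps(e+\omega))$ when $\eps\ne0$. The derivative $D_{(L,\omega)}\widetilde G$ is continuous, and we have just shown that it is invertible at $(0,L_*,0)$. The implicit function theorem gives the curve, and the quoted theorem states that $G$ has no other nontrivial zeros near $p_*$. For small $\eps\ne0$, the operator $D_{(L,\omega)}\widetilde G=(\eps^{-1}D_LG,D_wG|_{X_0})$ remains invertible along the curve. Thus $DG(p(\eps))$ is injective on $\R\times X_0=\ker\ell$.
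\end{proof}

\section{Monotonicity along the branch}\label{S4}

Let $\cO\subset Z$ be the set of onduloids of height $a$, and put $\cO^*=\cO\cup\{p_*\}$. The next result shows that a branch cannot leave $\cO$, except through $p_*$.

\begin{proposition}\label{nodal}
The set $\cO$ is open in $Z$, and $\cO^*$ is closed in $V$. Near $p_*$, the set $\cO$ coincides with $\{p(\eps):\eps>0\}$.
\end{proposition}

\begin{proof}
For $p\in Z$ consider the connected domains
\[
\Omega'=\Omega\cap\{0<t<L\},\qquad \Omega''=(\Omega\cap\{x_1>0\})/2L\Z .
\]
On each of them take the operator $-\Delta-f'(u)$, with the Robin condition of \eqref{lin} on $\partial\Omega$ and the Dirichlet condition on the flat part of the boundary. Denote the first two eigenvalues by $\Lambda_1'<\Lambda_2'$ and $\Lambda_1''<\Lambda_2''$. After pulling back by $\Theta$, the coefficients of the quadratic forms depend continuously on $p$ in the uniform norm. By the min-max formula, the eigenvalues are continuous on $Z$.

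Suppose that $\ell(p)>0$. Then $u_t$ and $u_{x_1}$ are nontrivial eigenfunctions with eigenvalue $0$, in $\Omega'$ and $\Omega''$ respectively. Therefore
\[
\Lambda_2'>0\iff\Lambda_1'=0\iff u_t\text{ does not change sign in }\Omega',
\]
and the same holds for $u_{x_1}$ in $\Omega''$. When the signs are constant they are negative, because $\ell(p)>0$ and $u_r<0$ on $\partial\Omega$. They are strict in the interior by the strong maximum principle. They are also strict on the Robin part of the boundary, since at a zero the normal derivative would vanish, against Hopf's lemma. Finally, $u_r<0$ implies $u>0$. We conclude that
\[
\cO=\{p\in Z:\ell>0,\ \Lambda_2'>0,\ \Lambda_2''>0\}=\{p\in Z:\ell>0,\ \Lambda_1'=\Lambda_1''=0\}.
\]
In particular $\cO$ is open in $Z$.

At $(L,w_0)$ we have $\Lambda_1'=\gamma_1+\pi^2/L^2$, and $\Lambda_1''=0$ because $\phi'<0$. So $\Lambda_2'$ and $\Lambda_2''$ are positive at $p_*$, and hence near it. With Proposition \ref{local}, this gives the last assertion.

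Let now $p\in V$ be a limit of onduloids. Then $p\in Z$, $\ell(p)\ge0$, $\Lambda_1'=\Lambda_1''=0$, and $u_t\le0$ in $\Omega'$. If $\ell(p)>0$, then $p\in\cO$. If $\ell(p)=0$, then $u_t$ vanishes on the axis, and so everywhere by the strong maximum principle. Thus $h$ is constant. Also $u>0$, since $\Lambda_1''=0$. As $u(0)=a$, uniqueness for the radial initial value problem gives $u=\phi$ and $h=R$. Then $\Lambda_1'=0$ forces $L=L_*$.
\end{proof}

\section{A priori estimates}\label{S5}

Throughout this section $(L,c,h,u)$ is an onduloid of height $a$, and $d=\dist(0,\partial\Omega)$. Put $F(s)=\int_0^sf$ and $M=(2\max_{[0,a]}F-2\min_{[0,a]}F)^{1/2}$. We begin with a gradient bound of Modica type \cite{M85,RSW23}, which has a short proof in our setting.

\begin{lemma}\label{grad}
We have $|\nabla u|\le M$. In particular $c\le M$ and $d\ge a/M$.
\end{lemma}

\begin{proof}
Let $P=|\nabla u|^2+2F(u)$. Then $\Delta P=2|D^2u|^2-2f(u)^2$ and $D^2u\nabla u=\frac12\nabla P-f(u)\nabla u$. Hence
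\[
\Delta P+2f(u)\frac{\nabla u\cdot\nabla P}{|\nabla u|^2}\ge0\qquad\text{where }\nabla u\ne0 .
\]
Suppose that $\max P>2\max_{[0,a]}F$, so that $\nabla u\ne0$ at all maximum points of $P$. An interior maximum would make $P$ constant, which is impossible because $\nabla u(0,0)=0$. So the maximum is the boundary value $c^2$, and Hopf's lemma gives $\partial_\nu P>0$ on all of $\partial\Omega$. But $\partial_\nu P=-2c^2H$ by \eqref{hess}, and $H\ge0$ at $t=0$, where $h$ is maximal. This contradiction shows that $P\le2\max_{[0,a]}F$.
\end{proof}

\begin{lemma}\label{hopf}
If $f(0)\ge0$, there is $A=A(n,f,a)>0$ such that $c\ge aAd\,e^{-Ad^2}$.
\end{lemma}

\begin{proof}
With $K=\|f'\|_\infty$ we have $\Delta u-Ku\le0$. Moreover $u(z)\ge a/2$ for $|z|\le a/(2M)$. For large $A$, the function $\frac a2(e^{-A|z|^2}-e^{-Ad^2})$ is a subsolution of $\Delta-K$ in the annulus $a/(2M)<|z|<d$. So it lies below $u$ there. It remains to compare normal derivatives at a point of $\partial\Omega$ with $|z|=d$.
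\end{proof}

In the rest of the section we suppose that $c\ge\delta>0$. Unless otherwise stated, constants depend only on $n$, $f$, $a$ and $\delta$. We first show that thin parts of $\Omega$ are short.

\begin{lemma}\label{thin}
There are $h_0,C>0$ such that, if $t_1\in[0,L]$ and $h(t_1)\le h_0$, then $L-t_1\le Ch(t_1)$.
\end{lemma}

\begin{proof}
Let $t_1<t_2\le L$, and integrate the equation over $\Omega\cap\{t_1<t<t_2\}$. Since $u_t\le0$ on $\{t=t_2\}$, we get
\[
\delta\int_{t_1}^{t_2}h^{n-1}\le\|f\|_\infty\int_{t_1}^{t_2}h^n+Mh(t_1)^n .
\]
With $h_0=\delta/(2\|f\|_\infty)$ this gives $\frac\delta2(t_2-t_1)h(t_2)^{n-1}\le Mh(t_1)^n$. Hence $t_2-t_1\le2^nMh(t_1)/\delta$ as long as $h(t_2)\ge h(t_1)/2$. Apply this to the successive intervals on which $h$ is halved, and sum the geometric series.
\end{proof}

Next we show that, where the curvature is bounded, two arcs of $\Gamma$ cannot enclose a thin piece of $D$. A similar use of the divergence theorem appears in \cite[Section 2]{HM}.

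\begin{lemma}\label{chart}
There are $\sigma,C>0$ with the following property. Let $q$, $\lambda$ and $v$ be as in \eqref{resc}, and suppose that $|\kappa|\le1/\lambda$ on $\Gamma\cap\mathbb D_\lambda(q)$. Then, in the variable $z$, the arc of $\Gamma$ through $0$ is the graph of a function $g$, the box $S_\sigma$ is contained in $D$, and
\[
\|g\|_{C^{3,\alpha}([-\sigma,\sigma])}+\|v\|_{C^{3,\alpha}(\overline{S_\sigma})}\le C .
\]
\end{lemma}

\begin{proof}
We work in the variable $z$. In the unit disc, $\partial D$ coincides with $\Gamma$, its curvature is at most $1$, and $|\nabla v|+|\Delta v|\le C$. The arc $\Gamma_0\subset\Gamma$ of length $1$ centered at $0$ is the graph of a function $g$ over an interval containing $[-\frac14,\frac14]$. We have $|g''|\le2$ and $|g(z_1)|\le z_1^2$, and $D$ lies immediately above $\Gamma_0$. By Lemma \ref{reg}, it is enough to find a uniform $\eps>0$ such that $S_{\eps^2}$ does not meet $\Gamma$.

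Suppose that it does. Let $\zeta(s)$, $|s|\le\frac18$, be an arc of $\Gamma$ parametrized by length, with $\zeta(0)\in S_{\eps^2}$. This arc does not meet $\Gamma_0$. Indeed, $\Gamma$ is embedded, so otherwise $\zeta(0)$ would be at distance less than $\frac12$ from $0$ along $\Gamma$, and would belong to $\Gamma_0$. The arc therefore lies above $\Gamma_0$, and
\[
-(\eps^2+|s|)^2\le\zeta_2(s)\le\eps^2+s\,\zeta_2'(0)+s^2/2 .
\]
Taking $s=\pm\eps$ we find $|\zeta_2'(0)|\le6\eps$. For small $\eps$, the part $|s|\le2\eps$ of the arc thus contains the graph of a function $g_1$ on $[-\eps,\eps]$, with $0<g_1-g\le16\eps^2$.

Let $W=D\cap\{|z_1|<\eps,\ g<z_2<g_1\}$. Inside the strip $|z_1|<\eps$, the boundary of $W$ is part of $\Gamma$ and contains the graph of $g$. The outer normal derivative of $v$ equals $-1$ on it. With $\eta=\eps-|z_1|$ we obtain
\[
\eps^2\le\int_{\partial W}\eta=-\int_W(\eta\Delta v+\nabla\eta\cdot\nabla v)\le C|W|\le C\eps^3 .
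\]
This is false for small $\eps$.
\end{proof}

We can now prove the main estimate. It does not depend on $L$, on $h(0)$ or on the neck radius.

\begin{proposition}\label{curv}
For each $r_0>0$ there is $C(r_0)$ such that $|\kappa|\le C(r_0)$ on $\Gamma\cap\{r\ge r_0\}$. Consequently, the conclusion of Lemma \ref{chart} holds at all points of $\Gamma\cap\{r\ge r_0\}$ with a uniform $\lambda=\lambda(r_0)$.
\end{proposition}

\begin{proof}
Let $J=u_r\nabla u_t-u_t\nabla u_r=u_r^2\nabla(u_t/u_r)$. Differentiating $\nabla u=-c\nu$ along $\Gamma$, we see that the tangential component of $J$ is $\pm c^2\kappa$. Hence
\begin{equation}\label{Jk}
|J|\ge\delta^2|\kappa|\quad\text{on }\Gamma .
\end{equation}
Let $\eta$ be Lipschitz with compact support in $\{r>0\}$. We compute $Q_1(u_t\eta)$ in two ways: by \eqref{id1}, writing $u_t\eta=u_r\cdot(\eta u_t/u_r)$, and by \eqref{id0}. This gives
\[
\int_Du_r^2\Big|\nabla\Big(\eta\frac{u_t}{u_r}\Big)\Big|^2r^{n-1}=\int_Du_t^2\Big(|\nabla\eta|^2+\frac{n-1}{r^2}\eta^2\Big)r^{n-1}.
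\]
Fix $q_0\in\Gamma$ with $r(q_0)\ge r_0$, and $s\in(0,1)$ with $\sqrt s\le r_0/2$. Choose the logarithmic cutoff $\eta$ which equals $1$ in $\mathbb D_s(q_0)$ and $0$ outside $\mathbb D_{\sqrt s}(q_0)$, so that $\int_{\R^2}|\nabla\eta|^2=4\pi/|\log s|$. On its support the weight $r^{n-1}$ varies by a factor of at most $3^{n-1}$. Using $|\nabla u|\le M$, we get
\begin{equation}\label{small}
\int_{D\cap\mathbb D_s(q_0)}|J|^2\,dr\,dt\le C\Big(\frac1{|\log s|}+\frac{s}{r_0^2}\Big).
\end{equation}

Let $q$ maximize $(s-|q-q_0|)\,|\kappa(q)|$ on $\Gamma\cap\overline{\mathbb D_s(q_0)}$, and suppose that the maximum exceeds $2$. Put $\lambda=1/(2|\kappa(q)|)$, so that $\lambda<(s-|q-q_0|)/4$. Then $\mathbb D_\lambda(q)\subset\mathbb D_s(q_0)$ and $\lambda\le\min\{1,r(q)/2\}$. By maximality, $|\kappa|\le\frac43|\kappa(q)|\le1/\lambda$ on $\Gamma\cap\mathbb D_\lambda(q)$.

Lemma \ref{chart} now provides a triangle in $D\cap\mathbb D_\lambda(q)$, with vertex $q$ and height $\sigma\lambda$, on which $|\nabla J|\le C\lambda^{-2}$. By \eqref{Jk}, $|J(q)|\ge\delta^2/(2\lambda)$. So $|J|\ge\delta^2/(4\lambda)$ on a part of the triangle of area at least $\lambda^2/C$. The left side of \eqref{small} is therefore at least a constant $\eps_1>0$, independent of $\lambda$ and $s$.

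Fix $s=s(r_0)$ so small that the right side of \eqref{small} is less than $\eps_1$. Then the maximum is at most $2$, and $|\kappa(q_0)|\le2/s$. For the last assertion take $\lambda=\min\{1,r_0/2,1/C(r_0/2)\}$.
\end{proof}

A point of $D$ close to $\Gamma$ lies on the inner normal through a nearest boundary point, and so in the corresponding box. Together with interior estimates, Proposition \ref{curv} therefore bounds the derivatives of $u$ up to order three in $\overline D\cap\{r\ge r_0\}$. If $h(L)\ge r_0$, it bounds them in all of $\overline\Omega$.

\section{Compactness and the limit of small necks}\label{S6}

In this section $p_k=(L_k,c_k,h_k,u_k)$ is a sequence of onduloids of height $a$ such that, for some $\delta>0$,
\begin{equation}\label{hyp}
c_k\ge\delta,\qquad \dist(0,\partial\Omega_k)\le1/\delta .
\end{equation}
We extend $u_k$ by zero to an $M$-Lipschitz function. We pass to subsequences without further mention, and assume that $c_k\to c\in[\delta,M]$.

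\begin{lemma}\label{bounded}
The sequences $h_k(0)$ and $L_k$ are bounded.
\end{lemma}

\begin{proof}
We show that otherwise a stable strip or a stable cylinder appears in the limit. We use the following remark. Given uniformly bounded monotone functions on intervals of length $l_k\to\infty$, there are subintervals with diverging lengths on which their oscillation tends to zero. To see this, divide the $k$-th interval into $\lfloor\sqrt{l_k}\rfloor$ equal parts.

\smallskip
\emph{Step 1.} Suppose that $h_k(0)\to\infty$. Let $\tau_k$ be the inverse of $h_k|_{[0,L_k]}$. By \eqref{hyp} and the symmetries, $\Gamma_k$ has a point with $r\le1/\delta$ and $0\le t\le\min\{L_k,1/\delta\}$. Hence, on $(1/\delta,h_k(0))$, the function $\tau_k$ is defined, decreasing, and smaller than $\min\{L_k,1/\delta\}$. Apply the remark to the sum of the two decreasing functions
\[
\tau_k(r)\qquad\text{and}\qquad\int_0^{\tau_k(r)}u_k(r,t)\,dt .
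\]
We obtain intervals $I_k$, with diverging lengths and centers $r_k\to\infty$, on which the oscillation of both tends to zero.

Thus $\tau_k(r_k+\cdot)$ converges locally uniformly to a constant $\tau$. By Proposition \ref{curv}, the curvature of these graphs and its derivative are bounded, so the convergence holds in $C^2_{loc}$. Moreover $\tau>0$, because the box at $(r_k,\tau_k(r_k))$ has a fixed size and cannot contain the boundary point $(r_k,-\tau_k(r_k))$.

In the strip $|t|<\tau$, the functions $u_k(r_k+\cdot,\cdot)$ converge to a function which is nonincreasing in $r$ and whose integral in $t$ does not depend on $r$. This limit is therefore an even function $\varphi(t)$. The $C^3$ bounds give
\[
\varphi''+f(\varphi)=0,\qquad\varphi(\tau)=0,\qquad\varphi'(\tau)=-c,
\]
and $\beta_k\to-f(0)/c$ locally uniformly on the translated graphs.

Let $\xi\in C_c^1(\R^2)$. Consider the function equal to $\xi(r-r_k,t)$ on $\{r\in I_k,\ |t|\le\tau_k(r)\}$, and to zero on the rest of $\overline{D_k}$. For large $k$, Lemma \ref{stab} shows that $Q_1$ is nonnegative on it. Dividing by $r_k^{n-1}$ and letting $k\to\infty$, we get
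\[
\int_{\{|t|<\tau\}}\big(|\nabla\xi|^2-f'(\varphi)\xi^2\big)-\frac{f(0)}c\int_{\{|t|=\tau\}}\xi^2\ge0 .
\]
This contradicts Lemma \ref{unst} with $m=1$.

\smallskip
\emph{Step 2.} Suppose that $L_k\to\infty$. By Step 1, the remark applies on $(0,L_k)$ to the sum of $h_k(t)$ and $\int_0^{h_k(t)}u_k(r,t)\,dr$. Let $t_k$ be the centers of the resulting intervals, so that $t_k\to\infty$ and $L_k-t_k\to\infty$. Then $h_k(t_k+\cdot)$ converges to a constant $R'$, and $R'\ge h_0$ by Lemma \ref{thin}. As in Step 1, the convergence holds in $C^2_{loc}$, and $u_k(\cdot,t_k+\cdot)$ converges to a radial solution $\varphi(x)$ in $B_{R'}$ with $\varphi(R')=0$ and $\varphi'(R')=-c$. Now $\beta_k\to(n-1)/R'-f(0)/c$.

If $\xi\in C_c^1(\R^{n+1})$ is radial in $x$, Lemma \ref{stab} gives $Q(\xi(\cdot,\cdot-t_k))\ge0$ for large $k$. In the limit this contradicts Lemma \ref{unst} with $m=n$.
\end{proof}

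We now control the slope of $h_k$. Parametrize $\Gamma_k$ by arc length as $\zeta_k(s)=(r_k(s),t_k(s))$, $s\in\R$, with $\zeta_k(0)=(h_k(0),0)$ and $t_k'>0$. The outer normal is $(t_k',-r_k')$. The first neck is reached at a value $s_k\le h_k(0)+L_k$, and these values are bounded. We may assume that $L_k\to L\ge0$, and that $\zeta_k(s)\to\zeta(s)=(r(s),t(s))$ locally uniformly. By Lemma \ref{grad}, $r(0)\ge a/M$. Let $I$ be the component of $\{s:r(s)>0\}$ containing $0$. By Proposition \ref{curv}, $\zeta_k\to\zeta$ in $C^3_{loc}(I)$.

\begin{lemma}\label{slope}
We have $t'>0$ on $I$.
\end{lemma}

\begin{proof}
Let $s_0\in I$. The boxes at $\zeta_k(s_0)$, and the restrictions of $u_k$ to them, converge in $C^3$. In the limit box, $\psi=-\lim\partial_ru_k$ is a nonnegative solution of a linear elliptic equation with bounded coefficients. On the curved side it satisfies $\partial_\nu\psi+\beta\psi=0$ and $\psi(\zeta(s))=c\,t'(s)$.

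If $t'(s_0)=0$, then $\psi$ and $\partial_\nu\psi$ both vanish at $\zeta(s_0)$. By Hopf's lemma and the strong maximum principle, $\psi\equiv0$ in the box, so $t'=0$ near $s_0$. The zero set of $t'$ is thus open and closed in $I$. It is empty because $t'(0)=1$.
\end{proof}

\begin{proposition}\label{compact}
If \eqref{hyp} holds and $\inf_kh_k(L_k)>0$, then a subsequence of $p_k$ converges to a point of $V$.
\end{proposition}

\begin{proof}
In this case $I=\R$, and Lemma \ref{slope} gives a positive lower bound for $t_k'$ on $[0,s_k]$. So $h_k$ is bounded in $C^3(\R)$, and $u_k$ is bounded in $C^3(\overline{\Omega_k})$. Hence $\hat h_k$ and $\hat u_k$ converge in $C^{2,\mu}$. The limits satisfy $\hat h>0$, and $\partial_r\hat u<0$ on $\partial\Sigma$.

It remains to see that $L>0$. Let $\psi=\partial_tu_k$ in $\Omega_k'=\Omega_k\cap\{0<t<L_k\}$. By \eqref{lin} and the trace inequality on each ball $\{|x|<h_k(t)\}$,
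\[
\int_{\Omega_k'}|\nabla\psi|^2=\int_{\Omega_k'}f'(u_k)\psi^2-\int_{\partial\Omega_k\cap\partial\Omega_k'}\beta_k\psi^2\le\int_{\Omega_k'}\big(|\nabla_x\psi|^2+C\psi^2\big).
\]
Since $h_k$ is decreasing, every nonempty section of $\Omega_k'$ with $x$ fixed is an interval starting at $t=0$, where $\psi=0$. Therefore $\int\psi^2\le L_k^2\int\psi_t^2\le CL_k^2\int\psi^2$, and $L_k$ is bounded away from zero.
\end{proof}

\begin{proposition}\label{balls}
If \eqref{hyp} holds and $h_k(L_k)\to0$, then \eqref{P} has a radial solution $\Phi$ with $\Phi(0)=a$ in a ball of $\R^{n+1}$, of radius $\rho$. The whole sequence satisfies $L_k\to\rho$, $c_k\to-\Phi'(\rho)$ and \eqref{chain}.
\end{proposition}

\begin{proof}
\emph{Step 1: the limit domain.} Now $I=(-s_*,s_*)$, with $s_*\le\liminf s_k$ and $r(s_*)=0$. For $s<s_*$ close to $s_*$, Lemma \ref{thin} gives $0\le L-t(s)\le Cr(s)$. Hence $t(s_*)=L$. By Lemma \ref{slope}, $L>0$ and $\zeta(I)$ is the graph $\Gamma$ of a positive even function $h\in C^3(-L,L)$, which tends to $0$ at $\pm L$. Moreover $h_k\to h$ in $C^3_{loc}(-L,L)$.

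Let $\Omega=\{|t|<L,\ |x|<h(t)\}$, let $D$ be its meridian section, and let $u=\lim u_k$. Then $u$ is $C^3$ on $\overline\Omega$ except possibly at the two poles $(0,\pm L)$. Away from them it satisfies the equation and both boundary conditions in \eqref{P}. Also $|\nabla u|\le M$ and $u(0,0)=a$. By Lemma \ref{slope} and the strong maximum principle, $u_r<0$ in $D\cup\Gamma$. In particular $u>0$ in $\Omega$.

\smallskip
\emph{Step 2: the limit is a ball.} We cannot use Serrin's theorem, since $\partial\Omega$ is not known to be smooth at the poles. However, \eqref{id1} holds for $u$ whenever $\eta$ vanishes near the axis. Applying it with $\psi=u_r$ and with $\psi=\chi=tu_r-ru_t$, we get
\begin{equation}\label{rot}
\int_Du_r^2\Big|\nabla\Big(\eta\frac{\chi}{u_r}\Big)\Big|^2r^{n-1}=Q_1(\chi\eta)=\int_D\chi^2|\nabla\eta|^2r^{n-1}.
\end{equation}
Given $\eps>0$, choose a logarithmic cutoff $0\le\eta_1\le1$ which vanishes near the poles, equals $1$ at distance at least $\eps$ from them, and satisfies $\int_{\R^2}|\nabla\eta_1|^2\le\eps$. Let $\eta_2=\min\{1,(r/\eps'-1)^+\}$ and $\eta=\eta_1\eta_2$.

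The function $\chi$ is bounded in $D$. On the support of $\eta_1$ we have $|\chi|\le C(\eta_1)\,r$, because $u$ is $C^2$ there and $u_r$ vanishes on the axis. So the right side of \eqref{rot} is at most $C\eps+C(\eta_1)(\eps')^n$. Letting first $\eps'\to0$ and then $\eps\to0$, we find that $\chi/u_r$ is constant in $D$. It vanishes at $t=0$, so $\chi\equiv0$.

On $\Gamma$ we have $\chi=-c(tt'+rr')$. Hence $r^2+t^2$ is constant on $\Gamma$, and $\Omega$ is the ball of radius $L$. Since $\chi\equiv0$, the function $u$ is radial in this ball.

\smallskip
\emph{Step 3: convergence.} It follows that $u$ is given in $\Omega$ by the solution of
\[
\Phi''+\frac ns\Phi'+f(\Phi)=0,\qquad \Phi(0)=a,\quad\Phi'(0)=0 .
\]
Moreover $L$ is the first zero $\rho$ of $\Phi$, and $c=-\Phi'(\rho)$. The monotonicity of $h_k$ on $[0,L_k]$ extends its uniform convergence up to the necks. Periodicity and the Lipschitz bound then give \eqref{chain}. The limit does not depend on the subsequence, so the whole sequence converges.
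\end{proof}

\section{The global bifurcation argument}\label{S7}

Let $\cC^*$ be the connected component of $p_*$ in $\cO^*$, and put $\cC=\cC^*\setminus\{p_*\}$. By Proposition \ref{nodal}, $\cC^*$ is closed in $V$, and near $p_*$ it is the arc $\{p(\eps):\eps\ge0\}$. Since $p_*$ is the endpoint of this arc, $\cC$ is connected as well.

\begin{proposition}\label{global}
The set $\cC^*$ is not compact.
\end{proposition}

\begin{proof}
Suppose that it is. By Lemma \ref{fred} and the Lyapunov--Schmidt reduction, $Z$ is locally compact, and so is its closed subset $\cO^*$. A compact component of a locally compact metric space has a compact open neighborhood. Let $K\subset\cO^*$ be such a neighborhood of $\cC^*$. By Proposition \ref{nodal}, $K\setminus\{p_*\}$ is open in $Z$. Since $\ell>0$ on this set and $K$ is compact, we can fix a small $\eps>0$ with
\[
K\cap\{\ell=\eps\}=\{p(\eps)\}.
\]

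The set $K_\eps=K\cap\{\ell\ge\eps\}$ is compact. So there is a finite dimensional subspace $E\subset Y$ with $\operatorname{Im}DG(p)+E=Y$ for all $p\in K_\eps$. Choose an open neighborhood $\mathcal U\subset V$ of $K_\eps$ on which this identity persists and $DG$ is Fredholm of index $1$, and such that $\mathcal U\cap Z\subset K$. Then $\mathcal M=\mathcal U\cap G^{-1}(E)$ is a $C^1$ manifold of dimension $\dim E+1$, and
\[
\mathcal G=(G,\ell):\mathcal M\to E\times\R
\]
is a $C^1$ map between manifolds of the same dimension.

Let $\mathcal W$ be a relatively compact open neighborhood of $K_\eps$ in $\mathcal M$. For $\tau\ge\eps$, all preimages of $(0,\tau)$ lie in $K_\eps$, so none lies on $\partial\mathcal W$. The Brouwer degree modulo $2$ of $\mathcal G$ in $\mathcal W$ at $(0,\tau)$ is therefore independent of $\tau\ge\eps$. It is $0$ for large $\tau$, because there are no preimages. For $\tau=\eps$ the only preimage is $p(\eps)$, which is a regular point by Proposition \ref{local}. So the degree is $1$, a contradiction.
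\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
If $\dist(0,\partial\Omega)$ is unbounded on $\cC$, interior estimates give (B). Suppose then that it is bounded, and that (C) fails. If $f(0)<0$, this means that $\inf_\cC c>0$. If $f(0)\ge0$, the same follows from Lemmas \ref{grad} and \ref{hopf}. So every sequence in $\cC$ satisfies \eqref{hyp}.

By Proposition \ref{compact}, and since $\cC^*$ is closed in $V$, the sets $\{p\in\cC^*:h(L)\ge\eps\}$ are compact. Proposition \ref{global} then forces $\inf_\cC h(L)=0$. The neck radius is continuous on the connected set $\cC^*$ and equals $R$ at $p_*$, so it takes every value in $(0,R)$. The remaining assertions of (A) are Proposition \ref{balls}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The hypotheses exclude (B) and (C), so (A) holds.

In the analytic case, choose the extension of $f$ to be analytic near $[0,a]$. Then $G$ is analytic near each point of $\cO$. By the Lyapunov--Schmidt reduction and Proposition \ref{nodal}, $\cO$ is locally homeomorphic to a finite dimensional real analytic set. Such sets can be triangulated \cite{L64}, so $\cC^*$ is locally path connected, and hence path connected.

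Let $N_j=\{p\in\cC^*:h(L)<2^{-j}R\}$, $j\ge1$. The components of $N_j$ are open and path connected. Since $\cC^*$ is connected, the neck radius has supremum $2^{-j}R$ on each of them. So a component that meets $N_{j+1}$ also meets the compact set $\{p\in\cC^*:h(L)=2^{-j-1}R\}$, and there are only finitely many such components. By induction we can choose components $W_j$ of $N_j$ with $W_{j+1}\subset W_j$ and $\inf_{W_j}h(L)=0$.

Pick $p_j\in W_j$. Join $p_*$ to $p_1$ in $\cC^*$, and $p_j$ to $p_{j+1}$ in $W_j$. The neck radius tends to zero along the resulting path, and (A) gives the convergence.
\end{proof}

We finally verify the examples of the introduction. In cases (1) and (2), a solution of \eqref{entire} is superharmonic, positive and nonconstant. This is impossible for $n=1$. Let $n\ge2$. In case (1), a multiple of $U$ would satisfy $-\Delta U\ge U^{\frac{n+1}{n-1}}$ in $\R^{n+1}$, and this inequality has no positive solution \cite[Theorem 8.4]{QS}. In case (2) we use the theorem of Gidas and Spruck \cite{GS}: the equation $\Delta U+U^q=0$ has no positive solution in $\R^{n+1}$ for $1<q<q_S$.

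To check Assumption 1 in these two cases, let $\phi$ be the radial solution in $\R^n$ with $\phi(0)=a$. From $r^{n-1}\phi'(r)=-\int_0^rs^{n-1}f(\phi)\,ds$ we see that $\phi'<0$ for $r>0$, up to and including the first zero of $\phi$. Such a zero exists, since otherwise $\phi$ would solve \eqref{entire}.

In case (3), the rescaling $a^{-1}U(a^{(1-q)/2}\,\cdot)$ turns the equation into $\Delta U+U^q-a^{1-q}U=0$, with height $1$. Solutions of \eqref{entire} with $a\to\infty$ would thus subconverge to a solution excluded in case (2). Assumption 1 for large $a$ follows from case (2) by continuous dependence for the radial equation.

\begin{remark}\label{sharp}
Alternatives (B) and (C) do occur.

Let $n\ge2$ and $f(u)=u^q$, with $q\ge q_S$ and $(n-2)q<n+2$. The exponent is subcritical in $\R^n$, so Assumption 1 holds. By the Pohozaev identity there is no positive Dirichlet solution in a ball of $\R^{n+1}$. Thus (A) and (C) fail, and (B) holds.

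Let now $n=1$, $f(u)=u-1$ and $\phi=1+2\cos x$, so that $R=2\pi/3$ and $a=3$. The radial solution of height $3$ in the plane is $1+2J_0$, where $J_0$ is the Bessel function. It never vanishes, because $\min J_0>-1/2$, so (A) fails. If (B) held, $-U_x$ would be a nonnegative solution of $\Delta\psi+\psi=0$ in the half-plane $x>0$. It would then vanish identically, since the half-plane contains discs with first Dirichlet eigenvalue less than $1$. So $U=1+2\cos t$, which changes sign. Hence only (C) holds.
\end{remark}

\end{document}
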